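# A converse to the functional Itô formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which nonanticipative functionals transform semimartingales into semimartingales. Given a semimartingale $X$, we show that an adapted process is a semimartingale in every enlarged filtration in which $X$ is one if and only if it is the sum of a process of finite variation and a stochastic integral with respect to $X$ whose integrand has bounded paths. Consequently, every Borel functional which preserves continuous semimartingales satisfies an Itô formula, with a derivative which is computed pathwise and does not depend on the law of the process.

For functions the criterion is explicit. A function on $\mathbb R^d$ preserves semimartingales if and only if it is a difference of convex functions. We also characterize the time-dependent functions with this property, and show that convexity in space and decrease in time are not sufficient, which answers a question of Lowther.

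## 1. Introduction

The Itô formula shows that a smooth function of a semimartingale is again a semimartingale, and expresses it through a stochastic integral. Meyer [26] extended both conclusions to convex functions. Following Dupire [12], Cont and Fournié [9, 10] extended them to path-dependent functionals $Y(t)=F_t(X_t)$, where $X(t)$ is the value of $X$ at time $t$ and $X_t$ is its path on $[0,t]$. If $F$ has one horizontal and two vertical derivatives, suitably continuous and bounded, then
$$Y(t)=Y(0)+\int_0^t\phi\cdot dX+A(t),\tag{1}$$
where $A$ has finite variation and $\phi$ is the vertical derivative of $F$. When $X$ and $Y$ are continuous martingales, (1) is a representation formula whose integrand can be computed from the path.

Much later work has relaxed or modified the assumptions on $F$; see [5] for concave functionals, [4] for functionals with a single vertical derivative, and [2, 17] for recent developments. Such results give sufficient conditions. They leave two questions open. Which functionals preserve semimartingales? Can a functional do so without satisfying a formula like (1)?

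The converse results we know concern a fixed Markov process. In particular, Çinlar, Jacod, Protter and Sharpe [8] showed that a function of a real Brownian motion is a semimartingale only if it is a difference of convex functions. This settles the case of functions of one variable. In dimension $d\ge2$ Brownian motion is no longer a sufficient test, as $|x|^{1/2}$ shows. To our knowledge, the converse of Meyer's theorem has remained open there even without path dependence; see [7] for the direct statement.

Our main result (Theorem 3.1) holds for arbitrary semimartingales, with or without jumps. An adapted process $Y$ is a semimartingale in every enlargement of the filtration in which $X$ is one *if and only if* (1) holds with $\sup_t|\phi(t)|<\infty$ almost surely. Since a functional does not see the filtration, it follows that every functional which preserves semimartingales satisfies (1). No continuity or differentiability is assumed.

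For continuous $X$, we show that the integrand is given by one functional $\nabla F$, the same for all laws (Theorem 4.2). This yields a pathwise martingale representation formula which requires neither smoothness of $F$ nor a representation property of $X$ (Corollary 4.3). We also show that every Itô process with continuous coefficients coincides, outside an event of small probability, with a functional in the smooth class of [10] (Theorem 4.4).

We then turn to functions, for which we obtain a deterministic criterion. A continuous function $f(t,x)$ preserves semimartingales if and only if it is locally a difference of two functions which are convex in $x$ and nondecreasing in $t$ (Theorem 5.2). In particular, the converse of Meyer's theorem holds in every dimension (Corollary 5.5).

Finally, we consider functions which are convex in $x$ and *nonincreasing* in $t$, as are many option prices. Lowther [25] asked whether these preserve semimartingales; see also [24]. He related the question to decompositions like that of Theorem 5.2 in dimension one, and proposed a candidate counterexample on numerical evidence. We prove that the answer is negative (Theorem 5.6).

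## 2. Semimartingales under enlargement of the filtration

We work on a finite interval $[0,T]$, on filtered probability spaces $(\Omega,\mathcal F,\mathcal F_t,\mathbb P)$ satisfying the usual hypotheses. Semimartingales and processes of finite variation are adapted and cadlag. We write $[\cdot,\cdot]$ for the quadratic covariation and $\langle\cdot,\cdot\rangle$ for its predictable compensator. Two standard facts will be used repeatedly [11, 28].

- **(F1)** (Bichteler–Dellacherie theorem.) An adapted cadlag process $Y$ is a semimartingale if and only if the integrals $\int_0^Th\,dY$ are bounded in probability as $h$ ranges over the predictable step processes with $|h|\le1$ on deterministic partitions. They are then bounded in probability over all predictable $h$ with $|h|\le 1$.
- **(F2)** The integral of a bounded predictable process does not change when the filtration is enlarged, provided the integrator remains a semimartingale. Two integrands whose paths agree on an event have the same integral on that event.

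A predictable process $\phi$ is *pathwise bounded* if $\sup_{t\le T}|\phi(t)|<\infty$ almost surely. Its integral is the eventual value of $\int\phi1_{\{|\phi|\le n\}}\cdot dX$, and is a semimartingale by (F1) and (F2).

### 2.1. Enlargements and domination

**Definition 2.1 (Enlargement).** An enlargement of $(\Omega,\mathcal F,\mathcal F_t,\mathbb P)$ is a filtered probability space $(\Omega',\mathcal G,\mathcal G_t,\mathbb P')$ together with a measure-preserving map $\pi:\Omega'\to\Omega$ such that $\pi^{-1}\mathcal F_t\subset\mathcal G_t$ for all $t$. We identify a process $X$ with $X\circ\pi$.

**Definition 2.2 (Domination).** A semimartingale $X$ *dominates* an adapted cadlag process $Y$ if $Y$ is a semimartingale in every enlargement in which $X$ is a semimartingale.

### 2.2. Enlargements with a prescribed drift

Let $\mathcal L$ be the convex set of real square-integrable martingales $L$ with $L(0)=0$ and $|\Delta L|\le1$. We say that $L$ is *carried* by a predictable set $D$ if $L=\int1_D\,dL$. A sequence in $\mathcal L$ is *disjoint* if its terms are carried by pairwise disjoint predictable sets.

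**Proposition 2.3.** *For every disjoint sequence $(L^k)$ there is an enlargement in which a locally bounded $\mathcal F_t$-local martingale $M$ is a semimartingale if and only if*
$$\sum_k\int_0^T|d\langle M,L^k\rangle|<\infty\qquad\text{a.s.}\tag{2}$$

The enlargement reveals at time $0$ one noisy sign for each $L^k$. Revealing finitely many signs is a case of Jacod's initial enlargement [18].

*Proof.* Divide each $L^k$ by $4$ and cut it at the successive times at which it has moved by $1/4$. The pieces form a disjoint sequence, and the sum in (2) is divided by $4$. We may thus assume $|L^k|\le1/2$. Let $D_k$ be disjoint sets carrying the $L^k$.

Let $\Omega'=\Omega\times\{-1,1\}^{\mathbb N}$, with coordinates $(\omega,(\varepsilon_k))$. Under $\mathbb P'$, let $\omega$ have law $\mathbb P$ and, given $\omega$, let the $\varepsilon_k$ be independent with means $L^k(T,\omega)$. Denote by $\mathcal G^n_t$ and $\mathcal G_t$ the usual augmentations of $\mathcal F_t\vee\sigma(\varepsilon_k,k\le n)$ and $\mathcal F_t\vee\sigma(\varepsilon_k,k\ge1)$.

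The law of $(\omega,\varepsilon_1,\dots,\varepsilon_n)$ has density $Z^n(T)$ with respect to the product of $\mathbb P$ and the uniform law, where $Z^n=\prod_{k\le n}(1+\varepsilon_kL^k)$. Since $[L^j,L^k]=0$ for $j\ne k$,
$$dZ^n=Z^n_-\sum_{k\le n}\frac{\varepsilon_k\,dL^k}{1+\varepsilon_kL^k_-}.$$
So $Z^n$ is a bounded positive martingale under the product measure.

Both sides of the asserted equivalence are local, so we may take $M$ bounded. By Girsanov's theorem [19, III.3.11],
$$M-\sum_{k\le n}A^k,\qquad A^k=\int\frac{\varepsilon_k\,d\langle M,L^k\rangle}{1+\varepsilon_kL^k_-},\tag{3}$$
is a $\mathcal G^n_t$-local martingale under $\mathbb P'$.

Suppose (2) holds. The increasing process $\sum_k\int_0^t|d\langle M,L^k\rangle|$ is predictable and cadlag, so after stopping it is bounded. The martingales (3) are then uniformly bounded and converge to $M-\sum_kA^k$. The limit has the martingale property with respect to $\mathcal G^m_t$ for every $m$, hence with respect to $\mathcal G_t$. Thus $M$ is a $\mathcal G_t$-semimartingale.

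Conversely, suppose $M$ is a $\mathcal G_t$-semimartingale. Let $s_k$ be a predictable sign of $d\langle M,L^k\rangle$ and set $h^n=\sum_{k\le n}\varepsilon_ks_k1_{D_k}$. By (F1), the variables $\int_0^Th^n\,dM$ are bounded in probability. By (F2) and (3), the canonical decomposition of $\int h^n\,dM$ in $\mathcal G^n_t$ is $R^n+B^n$, where
$$B^n(T)\ge\frac23\sum_{k\le n}\int_0^T|d\langle M,L^k\rangle|.$$
Passing to the martingale part only centers the jumps at predictable times, so $E[R^n](T)\le E[M](T)<\infty$. Hence $R^n(T)$, and therefore $B^n(T)$, is bounded in probability. This gives (2). ∎

## 3. A converse to the Itô formula

**Theorem 3.1 (Converse Itô formula).** *Let $X$ be an $\mathbb R^d$-valued semimartingale and $Y$ a real adapted cadlag process. The following are equivalent:*

1. *$X$ dominates $Y$.*
2. *There are a pathwise bounded predictable process $\phi$ and a process $A$ of finite variation such that*
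$$Y(t)=Y(0)+\int_0^t\phi\cdot dX+A(t),\qquad t\in[0,T].$$

Domination thus excludes both an orthogonal martingale of infinite variation and an unbounded integrand. Jeulin and Yor [20] found that revealing the terminal value of a Brownian motion $W$ destroys the semimartingale property of certain integrals $\int\phi\,dW$. By Theorem 3.1, some enlargement preserving $W$ as a semimartingale does this whenever $\phi$ has no pathwise bounded version.

The proof uses a duality between drifts and integrands, in the spirit of the optional decomposition theorem [15].

*Proof.* The implication 2 ⇒ 1 follows from (F1) and (F2). Assume 1. The trivial enlargement shows that $Y$ is a semimartingale.

*Step 1: Reduction to bounded martingales.* Up to processes of finite variation, $X$ and $Y$ are local martingales $M$ and $N$, null at $0$ and with bounded jumps. Processes of finite variation are semimartingales in every enlargement. By Proposition 2.3, every disjoint sequence therefore satisfies
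$$\sum_k\int_0^T|d\langle M,L^k\rangle|<\infty\ \text{ a.s.}\quad\Longrightarrow\quad\sum_k\int_0^T|d\langle N,L^k\rangle|<\infty\ \text{ a.s.}\tag{4}$$

It suffices to deduce from (4) that $N-\int\phi\cdot dM$ has finite variation for some pathwise bounded $\phi$. Property (4) is preserved when $M$ and $N$ are stopped, because one may stop the $L^k$ instead. Integrands found on successive stochastic intervals can be pasted together. We may therefore assume that $M$ and $N$ are bounded. Let $c$ be a bound for $|\Delta N|$.

Set $\kappa=\operatorname{tr}\langle M\rangle+\langle N\rangle$, and let $\mu(D)=E\int_0^T1_D\,d\kappa$, a finite measure on the predictable sets. For $L\in\mathcal L$, the Kunita–Watanabe inequality gives predictable densities $a_L,b_L\in L^2(\mu)$ with
$$d\langle M,L\rangle=a_L\,d\kappa,\qquad d\langle N,L\rangle=b_L\,d\kappa.$$
Define, with respect to $\mu$,
$$\psi_n=\operatorname*{ess\,sup}_{L\in\mathcal L}\,(b_L-n|a_L|)\in[0,\infty],$$
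choosing versions which are nonincreasing in $n$. Two elements of $\mathcal L$ can be pasted along a predictable set. Hence $\psi_n$ is the increasing limit of a sequence of nonnegative processes $b_L-n|a_L|$. Moreover,
$$b_L\,\Delta\kappa=\Delta\langle N,L\rangle\le c,\tag{5}$$
so $\psi_n$ is finite $\mu$-a.e. on $\{\Delta\kappa>0\}$.

*Step 2: Almost surely, $\int_0^T\psi_n\,d\kappa<\infty$ for some $n$.* Let $\Omega_0$ be the event on which all these integrals are infinite, and suppose $\mathbb P(\Omega_0)>0$. We claim that for all $n$ and $\delta>0$ there is $L\in\mathcal L$, carried by a set $D$ with $\mu(D)<\delta$, such that
$$b_L\ge n|a_L|,\qquad\int_0^Tb_L\,d\kappa\le1+c,\qquad\mathbb P\Big(\int_0^Tb_L\,d\kappa\ge1\Big)\ge\frac{\mathbb P(\Omega_0)}2.\tag{6}$$

The process $\kappa^\infty=\int1_{\{\psi_n=\infty\}}\,d\kappa$ is continuous by (5). For $K>0$ put
$$D^0=\{K<\psi_n<\infty\}\cup\{\psi_n=\infty,\ \kappa^\infty\le1/K\}.$$
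For large $K$ we have $\mu(D^0)<\delta$. On $\Omega_0$ we have $\int_0^T1_{D^0}\psi_n\,d\kappa=\infty$: the second set in the union gives this if $\kappa^\infty(T)>0$, and the first gives it otherwise.

By monotone convergence there is $L'\in\mathcal L$ with $b_{L'}\ge n|a_{L'}|$ such that $\Lambda=\int1_{D^0}b_{L'}\,d\kappa$ satisfies $\mathbb P(\Lambda(T)\ge1)\ge\mathbb P(\Omega_0)/2$. Take $D=D^0\cap\{\Lambda_-<1\}$ and $L=\int1_D\,dL'$. By (5) the jumps of $\Lambda$ are at most $c$, and (6) follows.

Now choose $L^j$ and $D_j$ inductively, satisfying (6) with $n=2^j$, and with $\mu(D_j)$ so small that
$$\int_{D_j}b_{L^i}\,d\mu\le2^{-j}\qquad\text{for all }i<j.$$
Put $D_i'=D_i\setminus\bigcup_{j>i}D_j$ and $\tilde L^i=\int1_{D_i'}\,dL^i$. The sequence $(\tilde L^i)$ is disjoint, and
$$\sum_i\int_0^T|a_{\tilde L^i}|\,d\kappa\le(1+c)\sum_i2^{-i},\qquad E\sum_i\int_0^T(b_{L^i}-b_{\tilde L^i})\,d\kappa\le\sum_i\sum_{j>i}2^{-j}<\infty.$$
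With probability at least $\mathbb P(\Omega_0)/2$, we have $\int_0^Tb_{L^i}\,d\kappa\ge1$ for infinitely many $i$. On this event $\sum_i\int_0^Tb_{\tilde L^i}\,d\kappa=\infty$, which contradicts (4).

*Step 3: Construction of the integrand on a predictable set.* Let $D$ be predictable with $C=\int_D\psi_n\,d\mu<\infty$. We show that for some predictable $\phi$ with $|\phi|\le n$, the martingale
$$R=\int1_D\,dN-\int1_D\,\phi\cdot dM$$
has finite variation.

The predictable $\phi$ with $|\phi|\le n$ form a convex, weakly compact subset of $L^2(\mu)$. The function
$$\Gamma(\phi,L)=\int_D(b_L-\phi\cdot a_L)\,d\mu$$
is affine in each variable and weakly continuous in $\phi$, and $\sup_L\min_\phi\Gamma\le C$. The minimax theorem [14] gives one $\phi$ such that
$$E[R,L](T)=\Gamma(\phi,L)\le C\qquad\text{for all }L\in\mathcal L.\tag{7}$$

Every multiple of the continuous martingale part $R^c$ lies in $\mathcal L$, so (7) forces $R^c=0$. Next, for $\eta>0$ let
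$$S(t)=\tfrac12\sum_{s\le t}\operatorname{sgn}(\Delta R(s))\,1_{\{|\Delta R(s)|>\eta\}}.$$
This process has integrable variation, and its compensator $\tilde S$ has jumps bounded by $1/2$. Hence $S-\tilde S\in\mathcal L$. The process $[R,\tilde S]=\int\Delta\tilde S\,dR$ is a martingale, so (7) gives $E[R,S](T)\le C$.

Letting $\eta\to0$, we obtain $E\sum_s|\Delta R(s)|\le2C$. The purely discontinuous martingale $R$ is therefore the compensated sum of its jumps, and has finite variation.

*Step 4: Conclusion.* The predictable sets $G_n=\{(t,\omega):\int_0^t\psi_n\,d\kappa\le n\}$ increase with $n$ and satisfy $\int_{G_n}\psi_n\,d\mu\le n$. By Step 2, almost surely $G_n$ contains all of $[0,T]$ for large $n$.

Apply Step 3 on $G_n\setminus G_{n-1}$, with $G_0=\emptyset$, to obtain $\phi_n$ and $R_n$. Set $\phi=\sum_n\phi_n1_{G_n\setminus G_{n-1}}$. On the event that $G_n$ contains $[0,T]$, we have $|\phi|\le n$ and $N-\int\phi\cdot dM=R_1+\dots+R_n$. This completes the proof. ∎

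## 4. Functional Itô calculus and martingale representation

A functional of the path is unaffected by an enlargement. Thus, if a functional maps all semimartingales to semimartingales, then $X$ dominates its image and Theorem 3.1 applies. For continuous semimartingales, the setting of [10], the integrand can be chosen independently of the law.

### 4.1. Pathwise derivative of a Borel functional

**Definition 4.1.** A *nonanticipative functional* is a Borel map $(t,x)\mapsto F_t(x_t)$ on $[0,T]\times C([0,T],\mathbb R^d)$ whose value depends only on $t$ and on the restriction $x_t$ of $x$ to $[0,t]$. It *preserves continuous semimartingales* if $F_t(X_t)$ is a semimartingale for every continuous semimartingale $X$, on every filtered probability space.

We define a derivative of $F$ through pathwise covariations, a device used in [27] to aggregate hedging strategies. Put $z(t)=(x(t),F_t(x_t))$, $\tau^n_0=0$, and
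$$\tau^n_{k+1}=T\wedge\inf\{s\in\mathbb Q:\ \tau^n_k<s\le T,\ |z(s)-z(\tau^n_k)|>2^{-n}\},$$
$$[z](t)=\lim_n\sum_k\big(z(\tau^n_{k+1}\wedge t)-z(\tau^n_k\wedge t)\big)^{\otimes2}.$$
If $z$ is the path of a semimartingale, this limit is almost surely its quadratic variation [3, 22]. Denote by $[x]$ and $[x,F]$ the corresponding blocks of $[z]$, and let $\kappa=\operatorname{tr}[x]$. Set
$$c(t)=\lim_n\frac{[x](t)-[x](t-1/n)}{\kappa(t)-\kappa(t-1/n)},\qquad\gamma(t)=\lim_n\frac{[x,F](t)-[x,F](t-1/n)}{\kappa(t)-\kappa(t-1/n)}.$$
Let $p=c^+\gamma$, where $c^+$ is the Moore–Penrose inverse. Let $m(t)$ be the $d\kappa$-essential supremum of $|p|$ on $[0,t]$, and define
$$\nabla F_t(x_t)=p(t)\,1_{\{|p(t)|\le m(t)\}}.\tag{8}$$
Each quantity is set to $0$ where it is undefined. All these operations are Borel and use only $x_t$. So $\nabla F$ is a nonanticipative functional, and $\nabla F_t(X_t)$ is predictable for every continuous adapted $X$.

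**Theorem 4.2 (Functional Itô formula: necessary and sufficient form).** *A nonanticipative functional $F$ preserves continuous semimartingales if and only if, for every continuous semimartingale $X$, the process $\nabla F_t(X_t)$ is pathwise bounded and*
$$F_t(X_t)-F_0(X_0)-\int_0^t\nabla F_u(X_u)\cdot dX(u)\tag{9}$$
*is a process of finite variation.*

*Proof.* Sufficiency is clear. If $F$ preserves continuous semimartingales, then $X$ dominates $Y(t)=F_t(X_t)$. Let $\phi$ be given by Theorem 3.1. Since $X$ is continuous, $d[X,Y]=d[X]\,\phi$.

By Lebesgue's differentiation theorem, $d[X]=c\,d\kappa$ and $\gamma=c\phi$ for $d\kappa$-almost every $t$. At such times $p=c^+c\phi$ is the orthogonal projection of $\phi$ on the range of $c$. Hence $m(T)\le\sup_t|\phi(t)|$, and $\nabla F$ is pathwise bounded.

For each rational $K$, the set $\{t:m(t)\le K\}$ is an initial interval on which $|p|\le K$ almost everywhere. So $|p(t)|\le m(t)$ for $d\kappa$-almost every $t$, and therefore $c(\phi-\nabla F)=0$ almost everywhere. The continuous semimartingale $\int(\phi-\nabla F)\cdot dX$ then has zero quadratic variation, so it has finite variation. This proves the assertion about (9). ∎

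The proof shows that any integrand for which (1) holds agrees with $\nabla F$ in the directions charged by $d[X]$. In particular, by [10, Theorem 4.1], $\nabla F$ extends Dupire's vertical derivative. The theorem also covers the running maximum, local times and the Lévy area, which have no representation in the smooth class of [10].

### 4.2. A martingale representation formula

**Corollary 4.3.** *Suppose $F$ preserves continuous semimartingales. If $X$ is a continuous local martingale and $Y(t)=F_t(X_t)$ is a local martingale, then*
$$Y(t)=Y(0)+\int_0^t\nabla F_u(X_u)\cdot dX(u).$$

*Proof.* The process (9) is a predictable local martingale of finite variation, null at $0$, so it vanishes. ∎

The filtration of $X$ may carry martingales orthogonal to $X$, as in a stochastic volatility model. The corollary shows that no functional which preserves continuous semimartingales can produce a nonconstant one.

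### 4.3. Smooth representations

For a fixed $X$, the smooth functionals already describe most processes of the form (1). Recall from [10] that, for a functional on cadlag paths, the horizontal derivative $\mathcal DF$ is the right derivative in time along the path frozen at $t$. The vertical derivative $\nabla_xF$ is the gradient with respect to a jump added at time $t$.

The class $\mathbb C^{1,2}_b$ consists of the functionals for which $F$, $\nabla_xF$ and $\nabla_x^2F$ are left-continuous for the uniform distance between stopped paths, $\mathcal DF$ is continuous at fixed times, and the derivatives are bounded on bounded sets. The next result is an analogue of Alberti's Lusin theorem for gradients [1].

**Theorem 4.4.** *Let $X$ be a continuous semimartingale, and let $\phi$ and $b$ be continuous processes adapted to its completed natural filtration. For every $\varepsilon>0$ there is $F\in\mathbb C^{1,2}_b$ such that, with probability at least $1-\varepsilon$,*
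$$F_t(X_t)=\int_0^t\phi\cdot dX+\int_0^tb\,du\quad\text{and}\quad\nabla_xF_t(X_t)=\phi(t)\qquad\text{for all }t\in(0,T].$$

*Proof.* Call $\zeta_t(x)=\sum_ig_i(x)1_{(t_i,t_{i+1}]}(t)$ *cylindrical* if the sum is finite and each $g_i$ is a bounded continuous function of finitely many values $x(s)$, $s\le t_i$. For such $\zeta$, the functional
$$I^\zeta_t(x)=\sum_ig_i(x)\cdot\big(x(t\wedge t_{i+1})-x(t\wedge t_i)\big)$$
is left-continuous and is unchanged by horizontal extension. It satisfies $\nabla_xI^\zeta=\zeta$ and $\nabla^2_xI^\zeta=0$. For scalar cylindrical $\eta$, the functional $J^\eta_t=\int_0^t\eta_s\,ds$ lies in $\mathbb C^{1,2}_b$, with $\nabla_xJ^\eta=0$ and $\mathcal DJ^\eta_t=\eta_{t+}$.

Since $\phi$ and $b$ are continuous, cylindrical processes approximate them uniformly on $(0,T]$ in probability. Take approximations with errors at most $4^{-n}$ outside events whose probabilities sum to less than $\varepsilon/2$, and truncate their successive differences. This gives cylindrical $\zeta^n,\eta^n$, bounded everywhere by $C4^{-n}$, such that
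$$\sum_n\zeta^n(X)=\phi,\qquad\sum_n\eta^n(X)=b\qquad\text{on }(0,T]$$
with probability at least $1-\varepsilon/2$.

By localization and Doob's inequality, $\sum_n2^n\sup_t|I^{\zeta^n}_t(X)|$ is almost surely finite. Choose $\lambda$ so that this sum is less than $\lambda$ with probability at least $1-\varepsilon/2$. Let $\chi$ be a smooth compactly supported function with $\chi(u)=u$ on $[-1,1]$, and set
$$F=\sum_n\lambda2^{-n}\chi\big(2^nI^{\zeta^n}/\lambda\big)+\sum_nJ^{\eta^n}.$$
The $n$th term of the first series and its first two vertical derivatives are uniformly $O(2^{-n})$, $O(4^{-n})$ and $O(8^{-n})$. Its horizontal derivative is zero. The second series converges uniformly, as do its horizontal difference quotients. Hence $F\in\mathbb C^{1,2}_b$. On the intersection of the two events above, $\chi$ acts as the identity, and the claimed equalities follow from (F2). ∎

## 5. Functions of a semimartingale

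### 5.1. A necessary and sufficient condition

**Definition 5.1.** A function on a product $I\times B$ of an interval and a ball is *increasing-convex* if it is bounded, nondecreasing in $t\in I$ and convex in $x\in B$.

Write $B_R$ for the open ball of radius $R$ centered at $0$.

**Theorem 5.2.** *For a continuous function $f:[0,T]\times\mathbb R^d\to\mathbb R$, the following are equivalent:*

1. *$f(t,X(t))$ is a semimartingale for every semimartingale $X$.*
2. *$f(t,X(t))$ is a semimartingale for every bounded continuous martingale $X$.*
3. *For every $R$, $f$ is a difference of two increasing-convex functions on $[0,T]\times B_R$.*

The proof tests $f$ on finite martingales. A *tree* in $Q=I\times B$ is a finite binary tree whose nodes are labeled by points of $Q$ and whose edges carry transition probabilities. We require that the two children of a node $(t,x)$ have a common time $t'\ge t$, and positions, possibly equal, with mean $x$.

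Let $(\theta_k,Z_k)$ be the label after $k$ random steps from the root, frozen at the leaves. Put $f_k=f(\theta_k,Z_k)$, and let $\alpha_k$ be the conditional mean of $f_{k+1}-f_k$ given the current node. Define
$$S=\sum_k|\alpha_k|,\qquad V_Q(t,x)=\sup E[S],$$
where the supremum is over the trees in $Q$ with root $(t,x)$.

The first lemma is Burkholder's extremal function argument [6]; for its use with differences of convex functions see [21].

**Lemma 5.3.** *Let $Q$ be compact. If $V_Q$ is bounded, then $-V_Q+f$ and $-V_Q-f$ are increasing-convex on $Q$.*

*Proof.* Write $V=V_Q$. Let $t\le t'$ and $x=\lambda y+(1-\lambda)z$. Attach nearly optimal trees to the children $(t',y)$ and $(t',z)$ of the root $(t,x)$. This gives
$$V(t,x)\ge|\lambda f(t',y)+(1-\lambda)f(t',z)-f(t,x)|+\lambda V(t',y)+(1-\lambda)V(t',z).$$
Taking $t'=t$ gives convexity, and taking $y=z$ gives monotonicity. ∎

The semimartingale property only controls integrals in probability. The second lemma converts large expectations into events of fixed probability, by a stopping argument of John–Nirenberg type.

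**Lemma 5.4.** *Let $Q$ be compact. If $V_Q$ is unbounded, then for every $K$ there are a tree in $Q$ and numbers $h_k\in[-1,1]$, depending on the current node, such that*
$$\mathbb P\Big(\sum_kh_k(f_{k+1}-f_k)>K\Big)\ge\frac14.$$

*Proof.* Let $\beta=\max_Q|f|$, so that $|\alpha_k|\le2\beta$. Suppose that, for some $K$, every tree satisfies $\mathbb P(S>2K)\le1/2$. Fix a tree, and let $m$ be the largest value of $E[S]$ among the subtrees rooted at its nodes. In each subtree, stop when the partial sum of the $|\alpha_k|$ first exceeds $2K$. We obtain $m\le2K+2\beta+m/2$. Thus $V_Q\le4K+4\beta$, contrary to the hypothesis.

So for every $K$ some tree satisfies $\mathbb P(S>2K)>1/2$. Prune it at the stopping time just used, so that $S\le2K+2\beta$, and take $h_k=\operatorname{sgn}\alpha_k$. Then $\sum_kh_k(f_{k+1}-f_k)=S+U$, where $U$ is a sum of martingale differences. Expanding $f_{k+1}^2-f_k^2$ gives
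$$E[U^2]\le E\sum_k(f_{k+1}-f_k)^2\le\beta^2+2\beta E[S]\le5\beta^2+4\beta K.$$
For large $K$, Chebyshev's inequality gives $\mathbb P(|U|\ge K)\le1/4$, and the claim follows. ∎

*Proof of Theorem 5.2.* The implication 1 ⇒ 2 is trivial.

*Proof of 3 ⇒ 1.* Let $g$ be increasing-convex on $[0,T]\times B_R$. For each $t$, let $q(t,\cdot)$ be a Borel subgradient of $g(t,\cdot)$ on $B_{R/2}$, extended by $0$. Then $|q|\le4\|g\|_\infty/R$.

Fix a partition $(t_i)$, let $\Delta_i$ denote increments along it, and put $q_i=q(t_i,X(t_i))$. On the event $\{\sup|X|<R/2\}$, monotonicity and convexity give $\Delta_ig(\cdot,X)\ge q_i\cdot\Delta_iX$. Hence, for $|h_i|\le1$,
$$\Big|\sum_ih_i\Delta_ig(\cdot,X)\Big|\le\Big|\sum_ih_iq_i\cdot\Delta_iX\Big|+\Big|\sum_iq_i\cdot\Delta_iX\Big|+2\|g\|_\infty.$$
The right side is bounded in probability, uniformly over partitions and predictable $h$. Apply this to both terms of the decomposition of $f$, with $R$ large. By (F1), $f(t,X(t))$ is a semimartingale.

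*Proof of 2 ⇒ 3: local boundedness.* Fix $(t_0,x_0)$. Let $Q_r=I_r\times\overline B(x_0,r)$, where $I_r=[t_0,t_0+r]$ for all $r$, or $I_r=[t_0-r,t_0]$ for all $r$, whenever these intervals lie in $[0,T]$. We claim that $V_{Q_r}$ is bounded for some $r>0$.

Suppose not. By Lemma 5.4, we can choose inductively $r_n\le8^{-n}$ and a tree $(\theta^n_k,Z^n_k)$ in $Q_{r_n}$, with multipliers $h^n_k$, such that
$$\mathbb P\Big(\sum_kh^n_k\big(f(\theta^n_{k+1},Z^n_{k+1})-f(\theta^n_k,Z^n_k)\big)>n\Big)\ge\frac14.\tag{10}$$
The tree is finite and $f$ is continuous. We may therefore move its times slightly, keeping (10), so that they increase strictly along each branch and lie in the interior of a compact interval $J_n\subset I_{r_n}\setminus\{t_0\}$. Choosing $r_{n+1}<\operatorname{dist}(t_0,J_n)$ makes the $J_n$ disjoint.

We now join these trees into one martingale. Let $\epsilon_n=2^{-n-4}$. An *attempt to move by $v$* is a centered step which equals $v$ with probability $1-\epsilon_n$ and $-v(1-\epsilon_n)/\epsilon_n$ otherwise. Let $M^n$ start at $0$ and do the following during $J_n$:

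- attempt to move by $Z^n_0-x_0$, before time $\theta^n_0$;
- follow the increments of $Z^n$, at the times $\theta^n_k$;
- attempt to move by $x_0-Z^n_{\rm leaf}$, where $Z^n_{\rm leaf}$ is the final position of the tree.

All these steps can be realized continuously in the filtration of one real Brownian motion $W$. For a step scheduled on $[s,s']$, choose its outcome by comparing $W(s')-W(s)$ with a threshold, and interpolate by conditional expectations. Then $M^n$ is a continuous martingale which moves only during $J_n$, and $|M^n|\le4r_n/\epsilon_n\le64\cdot4^{-n}$. Thus $X=x_0+\sum_nM^n$ is a bounded continuous martingale.

With probability at least $1-2\sum_{n\ge1}\epsilon_n=7/8$, all attempts succeed. On that event every $M^n$ ends at $0$, so $X(\theta^n_k)=Z^n_k$ for all $n$ and $k$. The $\theta^n_k$ are stopping times. By (10), for every $n$, the integral of a predictable process bounded by $1$ with respect to $f(t,X(t))$ exceeds $n$ with probability at least $1/8$. This contradicts (F1) and proves the claim.

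*Proof of 2 ⇒ 3: patching.* We adapt Hartman's argument [16]. By Lemma 5.3, each box $Q_r$ just obtained carries a function $g$ such that $g\pm f$, and hence $g$, are increasing-convex. Extend $g$ to all times by making it constant in $t$ on each side of $I_r$. Put
$$\ell(x)=\frac{8\|g\|_\infty}{r}\Big(|x-x_0|-\frac r2\Big)-\|g\|_\infty.$$
Let $\tilde g=\max(g,\ell)$ for $|x-x_0|\le r$, and $\tilde g=\ell$ elsewhere. We have $\ell\le g$ for $|x-x_0|\le r/2$, and $\ell\ge g$ for $3r/4\le|x-x_0|\le r$. So $\tilde g$ is locally bounded, nondecreasing in $t$ and convex on $\mathbb R^d$, and it equals $g$ on $I_r\times B(x_0,r/2)$.

Use the same $r$ on both sides of $t_0$. Cover $[0,T]\times\overline{B_R}$ by finitely many of the sets $(t_0-r,t_0+r)\times B(x_0,r/2)$, and let $G$ be the sum of the corresponding functions $\tilde g$. The functions $G\pm f$ are locally convex in $x$ and locally nondecreasing in $t$. They are therefore increasing-convex on $[0,T]\times B_R$, and $f=\frac12(G+f)-\frac12(G-f)$. ∎

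**Corollary 5.5 (Converse of Meyer's theorem).** *For an arbitrary function $f:\mathbb R^d\to\mathbb R$, the following are equivalent:*

1. *$f(X)$ is a semimartingale for every semimartingale $X$.*
2. *$f(X)$ is a semimartingale for every bounded continuous martingale $X$.*
3. *$f$ is the difference of two convex functions on $\mathbb R^d$.*

*Proof.* Only 2 ⇒ 3 needs proof. We first check that $f$ is continuous. Suppose $|x_n-x_0|\le8^{-n}$ and $|f(x_n)-f(x_0)|\ge\eta>0$ for all $n\ge1$. Apply the construction above with $t_0=0$ and with the $n$th tree reduced to its root $x_n$. With probability at least $7/8$, the resulting martingale starts at $x_0$ and visits the points $x_n$ at times decreasing to $0$. Then $f(X)$ is not right-continuous, a contradiction.

By Theorem 5.2, $f$ is a difference of convex functions on every ball. By Hartman's theorem [16], a function on $\mathbb R^d$ which is locally a difference of convex functions is globally so. ∎

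The proof of Theorem 5.2 returns infinitely often to a neighborhood of one point, which a stopped path cannot do. We do not claim an analogue of condition 3 for general path-dependent functionals. For these, the characterization is Theorem 4.2.

### 5.2. An obstruction: convex functions which decrease in time

The direction of monotonicity in Theorem 5.2 cannot be reversed, even for functions with a continuous vertical derivative.

**Theorem 5.6.** *There are a continuous function $f:[0,T]\times\mathbb R\to\mathbb R$, convex in $x$ and nonincreasing in $t$, with $\partial_xf$ continuous, and a bounded continuous martingale $X$ such that $f(t,X(t))$ is not a semimartingale.*

The proof rests on the following lemma, proved in the Appendix. Let $Q=[T/3,2T/3]\times[-1,1]$.

**Lemma 5.7.** *For every $K$ there are smooth functions $f,C$ on $\mathbb R^2$ such that:*

- *(a) $\partial_x^2f$, $-\partial_tf$, $\partial_x^2C$ and $\partial_tC$ are positive;*
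- *(b) $f-(x^2/2-t)$, $C-(x^2/2+t)$ and their first derivatives in $x$ are bounded by $1$;*
- *(c) $\iint_Q(-\partial_tf)\,\partial_x^2C\,dt\,dx\ge K$.*

One may think of $\partial_x^2C$ as the marginal density of a martingale. Then (c) says that the time decay of $f$ accumulated along this martingale is large.

*Proof of Theorem 5.6.* Take $f_n,C_n$ from Lemma 5.7 with $K=4^n$, and put $f=\sum_{n\ge1}2^{-n}f_n$. By (a) and (b), $f$ has the stated regularity, convexity and monotonicity. By Theorem 5.2, it suffices to show that $f$ cannot be written as $g-h$ with $g,h$ increasing-convex on $[0,T]\times(-3,3)$.

Suppose it can. Let $\chi\ge0$ be smooth, supported in $(0,T)\times(-2,2)$ and equal to $1$ on $Q$. Write $(\cdot,\cdot)$ for the pairing of a distribution with a test function. Since $\partial_th\ge-\partial_tf\ge-2^{-n}\partial_tf_n$, property (c) gives
$$(\partial_th,\ \chi\,\partial_x^2C_n)\ge2^n.\tag{11}$$
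On the other hand, integration by parts gives
$$(\partial_th,\chi\,\partial_x^2C_n)+(\partial_x^2h,\chi\,\partial_tC_n)=-\iint\Big(h\,\partial_t\chi\,\partial_x^2C_n+\big(h\,\partial_x^2\chi+2\,\partial_xh\,\partial_x\chi\big)\partial_tC_n\Big)\,dt\,dx.$$
The second term on the left is nonnegative. Both $h$ and $\partial_xh$ are bounded on the support of $\chi$, because $h$ is bounded and convex in $x$. By (a) and (b), the integrals of $|\partial_x^2C_n|$ and $|\partial_tC_n|$ over $[0,T]\times[-2,2]$ are at most $6T$ and $4(T+2)$. The right side is therefore bounded in $n$, which contradicts (11). ∎

## Appendix: Proof of Lemma 5.7

If $u=f+iC$ solved the Schrödinger equation $-i\partial_tu=\partial_x^2u$, condition (a) would say that $\partial_x^2u$ takes values in the positive quadrant. We construct approximate solutions of this kind with large $L^2$ norm. The construction uses an analytic martingale [13], realized by oscillations at widely separated frequencies, as in proofs of Ornstein's $L^1$ non-inequalities [23].

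*An analytic martingale in the quadrant.* For $w=p+iq$ with $p,q>0$, put $\rho(w)=pq/(2(p+q))$, so that
$$\tfrac14\min(p,q)\le\rho(w)\le\tfrac12\min(p,q).$$
Let $\vartheta_1,\vartheta_2,\dots$ be independent uniform angles, and define
$$w_0=1+i,\qquad w_k=w_{k-1}+\rho(w_{k-1})e^{i\vartheta_k}.$$
Each $w_k=p_k+iq_k$ is a smooth function of $(\vartheta_1,\dots,\vartheta_k)$, with values in a compact subset of the open quadrant. Both $w_k$ and $w_k^2$ are martingales. Since $w_0^2=2i$,
$$E[p_k^2]=E[q_k^2],\qquad E[p_kq_k]=1.$$

The positive martingales $p_k$ and $q_k$ converge almost surely. Hence $\rho(w_k)\to0$, and the product of their limits is zero. If $E[q_k^2]$ were bounded, both martingales would converge in $L^2$, and that product would have mean $1$. Thus $E[q_k^2]\to\infty$. Fix $n$ such that $|Q|\,E[q_n^2]>K$.

*Realization by oscillations.* For frequencies $\lambda_1,\dots,\lambda_n$, substitute $\vartheta_k=\lambda_kx-\lambda_k^2t$ in the functions $w_k$, and set
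$$u(t,x)=(1+i)\Big(\frac{x^2}2+it\Big)-\sum_{k=1}^n\lambda_k^{-2}\rho(w_{k-1})\,e^{i\vartheta_k}.$$
The amplitude $\rho(w_{k-1})$ has bounded derivatives, with bounds depending only on $\lambda_1,\dots,\lambda_{k-1}$. Choose each $\lambda_k$ sufficiently large in terms of the preceding ones. Then the sum and its first derivative in $x$ are bounded by $1$, and both
$$\partial_x^2u-w_n\qquad\text{and}\qquad-i\partial_tu-w_n$$
are uniformly as small as we wish.

Let $f=\operatorname{Re}u$ and $C=\operatorname{Im}u$. Then (b) holds. Moreover,
$$\partial_x^2u=\partial_x^2f+i\,\partial_x^2C,\qquad-i\partial_tu=\partial_tC-i\,\partial_tf.$$
Both quantities lie in the open quadrant, which gives (a).

The product $(-\partial_tf)\,\partial_x^2C$ is uniformly close to $q_n^2$. Approximate $q_n^2$ by a trigonometric polynomial in the angles. For widely separated frequencies, each nonconstant monomial oscillates rapidly in $x$, so its integral over $Q$ is small. Hence $\iint_Qq_n^2\,dt\,dx$ is as close as we wish to $|Q|\,E[q_n^2]$, and (c) follows. ∎
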